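\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\CX}{\mathcal X}
\newcommand{\CT}{\mathcal T}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\im}{\mathrm{im}\,}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\title[Finite axiomatizability and strongly minimal sets]{Two finite axiomatizability results\\ for strongly minimal sets}
\author{Claude}
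\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a single sentence can axiomatize an uncountably categorical theory with non-trivial geometry. More precisely, let $K$ be a division ring which is not algebraic over a finite field. A pure $K$-vector space occurs as a strongly minimal set in such a theory if and only if $K$ is computable. The case $K=\Q$ refutes a conjecture of Hrushovski. Using two recent theorems of group theory, we then construct a finitely axiomatizable strongly minimal theory, as a finite cover of a pseudofinite one.
\end{abstract}

\maketitle

\section{Introduction}

Randriambololona and Starchenko \cite{RS} analysed the structure generated on $\C$ by the algebraic curves. It is strongly minimal with trivial geometry, yet for no $n\geq2$ do the curves in $n$ variables give quantifier elimination. Their obstruction is a parity: the odd and the even subsets of $\{1,\dots,n\}$ yield two configurations which agree on any $n-1$ coordinates but not on all of them \cite[Lemma 5.6]{RS}.

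We apply parities of this kind to another finiteness problem: which strongly minimal sets can be described by a single sentence? Morley \cite{Mo} asked whether an uncountably categorical theory can be finitely axiomatizable. (Such theories are always taken to be complete.) Zilber proved that a totally categorical theory cannot; see also \cite{CHL}. Peretyat'kin \cite{Pe} found an example with trivial geometry, and Baisalov's simplified version has Morley rank $2$ \cite[\S12.2]{Ho}. The main general restriction is due to Hrushovski:

\begin{fact}[\cite{Hr}]\label{hr}
The strongly minimal sets of a finitely axiomatizable uncountably categorical theory are locally modular.
\end{fact}

This leaves two problems, whose history is recounted in \cite{BB}.
\begin{enumerate}[(I)]
\item Is there a finitely axiomatizable uncountably categorical theory whose geometry is not trivial?
\item Is there a finitely axiomatizable strongly minimal theory?
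\end{enumerate}
An infinite division ring which is finitely presented as a ring would answer both. Hrushovski conjectured in \cite{Hr} that the division ring attached to any solution of (I) must be of this kind, and Blossier and Bouscaren \cite{BB} proved this for theories of strongly minimal groups. An infinite finitely presented group with finitely many conjugacy classes would answer (II); see Makowsky \cite{Ma} and Ivanov \cite{Iv}. We answer both questions positively, without using or producing such a ring or such a group.

In Section \ref{periodic} we show that one parity axiom on a double cover can forbid all the periodic points of a definable map, without adding structure to the base. Section \ref{vector} answers (I): \emph{every computable division ring which is not algebraic over a finite field is attached to a finitely axiomatizable uncountably categorical theory} (Theorem \ref{thmvector}). In particular Hrushovski's conjecture is false. These theories have Morley rank greater than one, because the parity is placed on tuples. In Section \ref{rankone} we answer (II): \emph{there is a finitely axiomatizable strongly minimal theory} (Theorem \ref{thmsm}). There the parity comes from a cohomology class of a $2$-group. The class is constructed in Section \ref{involutions}, after algebraic preparations in Sections \ref{free} and \ref{bimodules}.

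\medskip
\noindent{\bf Remark.} Sections \ref{periodic} and \ref{vector} use only textbook material. Theorem \ref{thmsm} relies on two results from preprints of 2026, which we quote as Facts \ref{burnside} and \ref{higman} and do not reprove.

Several ideas have antecedents. Finite axiomatization with extra symbols goes back to Kleene and to Craig and Vaught \cite{CV}, whose method does not preserve categoricity. Excluding cycles by means of a structure of higher rank is the idea behind \cite{Pe}. Parity gadgets like that of \cite{RS} appear in \cite{CFI}, and cohomology is used to study covers in \cite{AZ} and \cite{ST}. Algebraic sources are credited where they are used.

\section{Forbidding periodic points}\label{periodic}

Languages are finite and have finitely many sorts; one passes to a single sort by taking the disjoint union. Unless we say otherwise, definable means definable without parameters, uniformly in the models of the sentence at hand. Finite disjoint unions of definable sets count as definable sets. We write $\F$ for the field with two elements. Algebras, linear forms and unadorned tensor products are over $\F$.

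\begin{defi}
Let $\mathcal K$ be a class of infinite $L$-structures. A sentence $\sigma$, in a language with possibly more sorts and symbols, \emph{presents} $\mathcal K$ if
\begin{enumerate}
\item the $L$-parts of the models of $\sigma$ are exactly the members of $\mathcal K$,
\item every isomorphism between the $L$-parts of two models of $\sigma$ extends to an isomorphism of the models, and
\item every model of $\sigma$ has the same cardinality as its $L$-part.
\end{enumerate}
\end{defi}

\begin{lem}\label{torus}
Let $f\colon X\to X$ be a definable map on a non-empty definable set in the models of a sentence $\sigma_0$. The class of models of $\sigma_0$ in which $f$ has no periodic point is presented by a sentence.
\end{lem}

\begin{proof}
Add a sort $E$ and maps $\pi\colon E\to X^3$ and $\varphi_1,\varphi_2\colon E\to E$. Besides $\sigma_0$, the sentence says that
\begin{itemize}
\item each fibre of $\pi$ has two elements,
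\item $\varphi_1$ and $\varphi_2$ map the fibre over $(p,u,v)$ bijectively onto the fibres over $(p,fu,v)$ and $(p,u,fv)$ respectively,
\item $\varphi_1\varphi_2(e)\neq\varphi_2\varphi_1(e)$ if and only if $\pi(e)$ has the form $(p,p,p)$.
\end{itemize}
Different values of $p$ do not interact, so fix $p$ and number each fibre by $\F$. Then $\varphi_i$ adds some $b_i(u,v)\in\F$ to the number of a point over $(p,u,v)$. Let $U$ be the $\F$-vector space with basis $X$, and define $d\colon U\to U$ by $du=u+fu$. View $b_1,b_2$ as linear forms on $U\otimes U$. The last axiom becomes
\begin{equation}\label{flux}
b_1\circ(1\otimes d)+b_2\circ(d\otimes1)=c,
\end{equation}
where $c$ is the coefficient of $p\otimes p$. Renumbering the fibres adds to $(b_1,b_2)$ the pair $\big(a\circ(d\otimes1),\,a\circ(1\otimes d)\big)$, where $a$ is an arbitrary linear form.

If $p$ is periodic, let $\gamma\in U$ be the sum of its orbit. Then $d\gamma=0$, and evaluating (\ref{flux}) at $\gamma\otimes\gamma$ gives $0=1$.

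Suppose that $f$ has no periodic point. Then $d$ is injective, because $d\gamma=0$ implies that $f$ permutes the support of $\gamma$. By the K\"unneth formula the sequence
\[
0\longrightarrow U\otimes U\xrightarrow{(1\otimes d,\ d\otimes1)}(U\otimes U)^2\xrightarrow{(d\otimes1)+(1\otimes d)}U\otimes U
\]
is exact. Dualizing, we see that (\ref{flux}) has a solution and that any two solutions differ by a renumbering. Hence $E$ exists and is unique up to isomorphism over the base.
\end{proof}

Since a definable map can run a computation, the lemma applies to recursive lists of conditions.

\begin{prop}\label{machine}
Suppose that in the models of $\sigma_0$ we are given a definable permutation $s$ of a non-empty definable set $C$, definable sets $Z^+\subseteq Z$, and definable maps $g_1,\dots,g_m\colon Z\to Z$. Let $\mathcal W$ be a recursively enumerable set of words in $g_1,\dots,g_m$. Then some sentence presents the class of models of $\sigma_0$ in which
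\[
\text{$s$ has no periodic point,\quad and\quad $w(Z)\subseteq Z^+$ for all $w\in\mathcal W$.}
\]
\end{prop}

\begin{proof}
Take a deterministic counter machine \cite{Mi} with no halting state which, started with all counters at zero, prints the words of $\mathcal W$. The letters of a word are printed in the order in which they are to be applied, and each word is followed by an end mark. Let $l$ be the number of counters. Let $X$ be the set of tuples $(q,y,z,z',u_0,\dots,u_l)$, where $q$ is a state, $z,z'\in Z$ and $y,u_0,\dots,u_l\in C$. Let $\iota(y,z)$ be the tuple with the initial state, with $z'=z$ and with every $u_i$ equal to $y$.

We define $f\colon X\to X$. It fixes $y$ and $z$, and executes one instruction of the machine with $u_1,\dots,u_l$ as counters. A counter is increased by $s$, is decreased by $s^{-1}$, and is zero when it equals $y$. Printing $g_i$ replaces $z'$ by $g_i(z')$. Printing the end mark replaces $z'$ by $z$. At each step the clock $u_0$ is replaced by $su_0$. There is one exception to all of this: if the end mark is to be printed while $z'\notin Z^+$, then $f$ \emph{restarts}, that is, takes the value $\iota(y,z)$.

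Assume that $s$ has no periodic point. Because of the clock, a periodic orbit of $f$ contains a restart, and hence some $\iota(y,z)$. From $\iota(y,z)$ the map $f$ follows the true computation, and it eventually restarts if and only if $w(z)\notin Z^+$ for some $w\in\mathcal W$. So $f$ has a periodic point exactly when one of the required inclusions fails. Now apply Lemma \ref{torus} to the disjoint union of $f$ and $s$.
\end{proof}

\section{Vector spaces}\label{vector}

An infinite ring is \emph{computable} if its elements can be listed without repetition so that addition and multiplication are recursive.

\begin{thm}\label{thmvector}
Let $K$ be a division ring which is not an algebraic extension of a finite field. The following are equivalent.
\begin{enumerate}
\item $K$ is computable.
\item Some finitely axiomatizable uncountably categorical theory has a definable strongly minimal set on which the definable relations are exactly those of a $K$-vector space.
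\end{enumerate}
\end{thm}

\begin{proof}
Assume (2). The theory is complete and finitely axiomatizable, hence decidable, and $K$ is the ring of definable endomorphisms of a definable group. One can decide whether a formula defines such an endomorphism, and whether two formulas define the same one. One can also write formulas for sums and composites. So $K$ is computable.

Assume (1), and fix a computable listing $(k_n)_{n\in\Z}$ of $K$. By Jacobson's commutativity theorem some $\theta\in K^\times$ has infinite order. We first store infinitely many functions in a finite language, and then use Proposition \ref{machine} to make them the scalars of $K$.

\smallskip
\emph{Storing the functions.} There are two sorts, $V$ and $H$. Write $C=V\setminus\{0\}$. The sentence $\sigma_0$ says that
\begin{itemize}
\item $V$ is a non-zero abelian group and $s$ is an automorphism of $V$;
\item $H$ is partitioned into sets $H(y,x,z;u)$, indexed by $y,x,u\in C$ and $z\in V$, and $V$ acts simply transitively on each of them;
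\item $t$ is a permutation of $H$ which commutes with the action of $V$ and maps $H(y,x,z;u)$ onto $H(y,x,z;su)$;
\item $\alpha$ and $\omega$ are functions with $\alpha(y,x,z)\in H(y,x,z;y)$ and $\omega(y,x,z)\in H(y,x,z;x)$.
\end{itemize}
For each $n\in\Z$ we obtain a definable function $h_n\colon C\times V\to V$ from the equation
\[
t^n\alpha(y,s^ny,z)=\omega(y,s^ny,z)+h_n(y,z).
\]

Suppose that $s$ has no periodic point in $C$. Then the functions $h_n$ determine $H$ up to isomorphism over $V$. Indeed, fix $(y,x,z)$, choose one $t$-orbit above each $s$-orbit of the variable $u$, and use its points as origins. Above the orbit of $y$, choose the $t$-orbit of $\alpha(y,x,z)$. If $x$ lies in another orbit, choose above it the $t$-orbit of $\omega(y,x,z)$. Each $H(y,x,z;u)$ is now identified with $V$, and in these coordinates $t$ is the identity, $\alpha$ is $0$, and
\[
\omega(y,x,z)=\begin{cases}-h_n(y,z)&\text{if }x=s^ny,\\ 0&\text{if $x$ is not in the orbit of $y$.}\end{cases}
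\]
Conversely, these formulas define a model of $\sigma_0$ with any prescribed functions $h_n$.

\smallskip
\emph{Imposing the identities.} Let $\mathcal K$ be the class of models of $\sigma_0$ in which $s$ has no periodic point in $C$ and the following hold identically:
\begin{align*}
h_n(y,z)&=h_n(y',z),\\
h_n(y,z+z')&=h_n(y,z)+h_n(y,z'),\\
h_l(y,z)&=h_m(y,z)+h_n(y,z)&&\text{if }k_l=k_m+k_n,\\
h_l(y,z)&=h_m(y,h_n(y,z))&&\text{if }k_l=k_mk_n,\\
h_n(y,z)&=z&&\text{if }k_n=1,\\
h_n(y,z)&=sz&&\text{if }k_n=\theta.
\end{align*}
They say that $k_nz=h_n(y,z)$ makes $V$ a $K$-vector space in which $s$ is multiplication by $\theta$. In any $K$-vector space this multiplication has no non-zero periodic point. Thus every non-zero $K$-vector space underlies a member of $\mathcal K$, and every linear isomorphism extends to an isomorphism of members of $\mathcal K$.

These identities have the form required by Proposition \ref{machine}. Let $Z=C^r\times V^r\times H^r$ for a large fixed $r$, and call its coordinates registers. Let $g_1,g_2,\dots$ be the finitely many maps which overwrite one register by the result of applying to some registers one of the following operations: copying, $s^{\pm1}$, $t^{\pm1}$, $\alpha$, $\omega$, addition or subtraction in $V$, or the difference of two points of $H$. This last difference is taken to be $0$ for points in different $V$-orbits.

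To compute $h_n(y,z)$, copy $y$ and apply $s^{\pm1}$ repeatedly to get $x=s^ny$. Then load $\alpha(y,x,z)$, apply $t^{\pm1}$ the same number of times, and subtract $\omega(y,x,z)$. The number of registers needed does not depend on $n$. So for each identity we can effectively write a word in the $g_i$ which leaves the difference of its two sides in the first $V$-register. Let $Z^+$ be the set where that register is $0$. Proposition \ref{machine} now gives a sentence $\sigma$ presenting $\mathcal K$.

\smallskip
\emph{The theory of $\sigma$.} A model of $\sigma$ is infinite, has the cardinality of $V$, and is determined up to isomorphism by $\dim_KV$. As $K$ is countable, $\sigma$ is categorical in every uncountable cardinal, and it is complete by the \L o\'s--Vaught test.

The scalars are definable. Two tuples from $V$ which satisfy the same linear equations are conjugate under a linear automorphism, and this automorphism extends to the model. By compactness, the definable relations on $V$ are those of the vector space. Since the theory is stable, $V$ is stably embedded, so the same holds with parameters. In particular $V$ is strongly minimal.
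\end{proof}

\begin{cor}\label{conj}
There is a finitely axiomatizable uncountably categorical theory with non-trivial geometry whose division ring is $\Q$. Since $\Q$ is not even finitely generated as a ring, Hrushovski's conjecture fails.
\end{cor}

\begin{rem}
Among the reducts of the complex field, Theorem \ref{thmvector} applies to $(\C,+)$ and to its expansion by all algebraic scalars, whereas Fact \ref{hr} excludes the field itself. There is no conflict with \cite{BB}, since the theory of $V$ alone is not finitely axiomatizable.
\end{rem}

\section{Rank one}\label{rankone}

\begin{thm}\label{thmsm}
There is a finitely axiomatizable strongly minimal theory. Its geometry is trivial.
\end{thm}

The models will be finite covers of free actions of a $2$-group, that is, a group in which the order of every element is a power of $2$.

\begin{fact}[{\cite[Theorem 1.1]{O2}, \cite[Corollary 1.2]{O1}}]\label{burnside}
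There is a finitely presented, residually finite, non-amenable $2$-group $P$.
\end{fact}

Indeed, the finitely presented residually finite $2$-group of \cite{O2} has finite index in the Steinberg group of \cite{O1}, which is infinite with property (T) and hence not amenable. We fix such a $P$. Being finitely presented and residually finite, it has solvable word problem.

Recall that a module is of type $\FP_n$ if it has a free resolution which is finitely generated in degrees $\leq n$. Such a resolution can be started from any finite generating set \cite[VIII.4]{Br}.

\begin{clm}\label{class}
Let $G=P^9$. There are an $\F G$-module $M$ of type $\FP_2$ and a class $\xi\in\Ext^2_{\F G}(M,\F)$ whose restriction to every subgroup of order $2$ is non-zero.
\end{clm}

The claim is proved in Section \ref{involutions}. We first deduce the theorem from it.

\begin{proof}[Proof of Theorem \ref{thmsm}]
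Choose finitely many generators of $M$ which are linearly independent over $\F$, and a corresponding exact sequence
\[
F_2\xrightarrow{d_2}F_1\xrightarrow{d_1}F_0\longrightarrow M\longrightarrow0
\]
with each $F_i$ free of finite rank. Write $F_0=\F G\otimes\F^a$, so that $\F^a$ embeds in $M$. The class $\xi$ is represented by a $G$-invariant linear form $c$ on $F_2$ which vanishes on $\ker d_2$. Hence the equation
\begin{equation}\label{bdc}
b\circ d_2=c
\end{equation}
has a solution $b$ among the linear forms on $F_1$. By Claim \ref{class}, \emph{no solution is invariant under an involution of $G$}.

Let $(f_j)$ be the basis of $F_1$. Write $d_1f_j=\sum_{u\in\Omega}u\otimes v_{ju}$, where $\Omega\subseteq G$ is finite and contains $1$. The language has a unary function $x\mapsto x+\alpha$ for each $\alpha\in\F^a$, a binary relation for each generator in a finite presentation of $G$, and for each $j$ a relation $R_j$ with variables indexed by $\Omega$. The first two axioms on a structure $E$ are as follows.
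\begin{enumerate}
\item[(A1)] The group $\F^a$ acts freely. The binary relations are the preimages of graphs of permutations of $\bar E=E/\F^a$, and these permutations define a right action of $G$.
\item[(A2)] $R_j$ holds only of tuples $(x_u)$ lying over $(yu)_{u\in\Omega}$ for some $y\in\bar E$. For each tuple of this form there is $\beta\in\F$ such that, for all $(\alpha_u)$,
\[
R_j\big((x_u+\alpha_u)_u\big)\iff\sum_u\langle\alpha_u,v_{ju}\rangle=\beta .
\]
\end{enumerate}
Given a section $\rho\colon\bar E\to E$ and $y\in\bar E$, let $b_{\rho,y}$ be the linear form on $F_1$ whose value at $gf_j$ is the element $\beta$ attached to $R_j$ and the tuple $(\rho(ygu))_u$. Note that
\begin{equation}\label{equivariant}
b_{\rho,yg}(f)=b_{\rho,y}(gf)\qquad(g\in G,\ f\in F_1).
\end{equation}
Adding a function $\alpha\colon\bar E\to\F^a$ to $\rho$ adds $\hat\alpha\circ d_1$ to $b_{\rho,y}$, where $\hat\alpha(g\otimes v)=\langle\alpha(yg),v\rangle$. The last axiom is
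\begin{enumerate}
\item[(A3)] For every $y\in\bar E$, the forms $b_{\rho,y}\circ d_2$ and $c$ agree on the $\F G$-basis of $F_2$.
\end{enumerate}
This condition does not depend on $\rho$, and for each $y$ it involves only the values of $\rho$ at a fixed finite set of translates of $y$. So (A1)--(A3) form a single first-order sentence.

In a model, each $b_{\rho,y}$ solves (\ref{bdc}), by (\ref{equivariant}) and the invariance of $c$. It is also invariant under the stabilizer of $y$. This stabilizer therefore contains no involution, and so it is trivial. Thus $G$ acts freely on $\bar E$.

Call the preimage of a $G$-orbit a \emph{component}. No relation links different components. The component over $yG$ is identified by $\rho$ with a structure $E_b$ on $G\times\F^a$ which depends only on $b=b_{\rho,y}$. Conversely, every solution $b$ of (\ref{bdc}) defines a model $E_b$.

Two solutions $b,b'$ agree on $\im d_2=\ker d_1$. Hence $b-b'=\hat\alpha\circ d_1$ for some linear form $\hat\alpha$ on $F_0$. Subtracting a form which factors through $M$, we may assume that $\hat\alpha$ vanishes on $1\otimes\F^a$. The corresponding change of section is an isomorphism from $E_b$ to $E_{b'}$ which fixes $(1,0)$. A section can be chosen through any point. So, given any two points in any two models, there is an isomorphism between their components which maps one point to the other.

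The models are therefore the non-empty disjoint unions of copies of one countably infinite structure. The theory is uncountably categorical and complete. The components meeting a set $A$ lie in its algebraic closure, and the automorphisms fixing them pointwise are transitive on the remaining points. Hence there is only one non-algebraic $1$-type over $A$, and $\mathrm{acl}(A)$ is the union of these components. The theory is strongly minimal and trivial.
\end{proof}

\begin{rem}
Every automorphism of the $G$-set $\bar E$ lifts to $E$, so $E$ induces no further structure on $\bar E$. Since $G$ is residually finite, the theory of $\bar E$ is pseudofinite. Thus a pseudofinite strongly minimal structure can have a finite cover which is axiomatized by a sentence without finite models.
\end{rem}

\section{Free subalgebras}\label{free}

Although $P$ has no element of infinite order, matrices over its group algebra can store words. The next lemma refines the construction of Bartholdi \cite{Ba}, which gives an injection between free modules. We need freeness over a free algebra, and we obtain it by adding to his argument a suitable enumeration of the group.

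\begin{fact}[{\cite[Lemma 2.1]{Ba}}]\label{sets}
For every finite non-empty set $S$ there are a finite non-empty set $Y$ and subsets $X_s\subseteq Y$, for $s\in S$, such that whenever $s\in T\subseteq S$, the set $X_{s,T}=X_s\setminus\bigcup_{t\in T\setminus\{s\}}X_t$ has at least $|Y|/\big((1+\log|S|)\,|T|\big)$ elements.
\end{fact}

\begin{lem}\label{freelemma}
Let $\Sigma$ be a finite non-empty alphabet. For some $n$ there is a homomorphism from the free algebra $\F\langle\Sigma\rangle$ to $R=M_n(\F P)$ which makes $R$ a free right $\F\langle\Sigma\rangle$-module, and such that the augmentation $R\to M_n(\F)$ sends every letter to $1$.
\end{lem}

\begin{proof}
By non-amenability there are a finite set $S_0\ni1$ and $\kappa>1$ with $|\Omega S_0|\geq\kappa|\Omega|$ for all finite $\Omega\subseteq P$. Taking for $S$ a high power of $S_0$, we find an integer $m\geq(|\Sigma|+1)(1+\log|S|)$ such that
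\[
\delta(\Omega)=|\Omega S|-(m+1)|\Omega|\geq0\qquad\text{for all finite }\Omega.
\]
Call a finite set \emph{closed} if it minimizes $\delta$ among its finite supersets. The empty set is closed, and every finite set lies in a closed one.

For $p\in\Omega$ and $s\in S$ with $ps\notin\Omega$, put $T_s=\{t\in S: pst^{-1}\in\Omega\}$. This set contains $s$ but not $1$. Let $w(p,\Omega)$ be the sum of $1/|T_s|$ over these $s$. Suppose that $\Omega'\subsetneq\Omega$ and that $\Omega'$ is closed. Each point of $\Omega S\setminus(\Omega'S\cup\Omega)$ contributes $1$ to the sum below, so
\[
\sum_{p\in\Omega\setminus\Omega'}w(p,\Omega)\geq|\Omega S|-|\Omega'S|-|\Omega\setminus\Omega'|\geq m\,|\Omega\setminus\Omega'|.
\]
Hence $w(p,\Omega)\geq m$ for some $p\in\Omega\setminus\Omega'$. Exhaust $P$ by a chain of closed sets starting with $\emptyset$, and descend from each to its predecessor by removing such points one at a time. This gives an enumeration $p_0,p_1,\dots$ of $P$ with $w(p_j,\{p_0,\dots,p_j\})\geq m$ for all $j$.

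Take $Y$ and $X_s$ as in Fact \ref{sets}. Multiplying all of them by one finite set, we can make $n=|Y|$ as large as we wish. Put $U=(\F^Y)^\Sigma$, and for $s\neq1$ choose linear maps $\alpha_s\colon U\to\F^{X_s}\subseteq\F^Y$ independently and uniformly at random. Consider a family $(T_s)_{s\in S'}$ with $s\in T_s\subseteq S\setminus\{1\}$ and $\sum1/|T_s|\geq m$. The induced map
\begin{equation}\label{random}
U\longrightarrow\bigoplus_{s\in S'}\F^{X_{s,T_s}}
\end{equation}
is uniformly random, and its target has dimension at least $\dim U+n$. So it fails to be injective with probability at most $2^{-n}$. The number of families does not depend on $n$, and we may therefore assume that all the maps (\ref{random}) are injective. Choose $\alpha_1\colon U\to\F^Y$ so that $\sum_{s\in S}\alpha_s$ is the map $(v_a)_{a\in\Sigma}\mapsto\sum_av_a$.

Let $E=\F P\otimes\F^Y$, the module of rows of $R$. Define $\alpha\colon E^\Sigma=\F P\otimes U\to E$ by $\alpha(p\otimes u)=\sum_sps\otimes\alpha_s(u)$. This map commutes with the left action of $P$. So it has the form $(e_a)\mapsto\sum_ae_aa$ for a unique interpretation of the letters $a\in\Sigma$ in $R$. By the choice of $\alpha_1$, each letter has augmentation $1$.

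The \emph{height} of a non-zero element of $E$ or $E^\Sigma$ is the largest $j$ such that $p_j$ is in its support. Let $\phi\in E^\Sigma$ have height $j$, and put $p=p_j$ and $\Omega=\{p_0,\dots,p_j\}$. If $ps\notin\Omega$, the coefficient of $ps$ in $\alpha(\phi)$ is $\sum_{t\in T_s}\alpha_t(\phi(pst^{-1}))$. It agrees with $\alpha_s(\phi(p))$ on $X_{s,T_s}$. By the injectivity of (\ref{random}), one of these coefficients is non-zero. Thus $\alpha$ is injective and strictly increases height.

Choose a complement $E^\circ$ of $\im\alpha$ which is compatible with the filtration by height. Induction on height shows that the spaces $E^\circ w$, for words $w$ in $\Sigma$, span $E$. Since $E=E^\circ\oplus\bigoplus_aEa$ and each letter acts injectively, induction on word length shows that $E^\circ\otimes\F\langle\Sigma\rangle\to E$ is injective. So $E$ is free, and hence so is $R\cong E^n$.
\end{proof}

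\section{Bimodules}\label{bimodules}

We now represent an arbitrary finitely presented augmented algebra by endomorphisms of a finitely presented $\F[P^4]$-module. This plays the role that the construction of Rips \cite{Ri} plays for groups.

Finiteness properties of a $B$-$\Lambda$-bimodule refer to the ring $B\otimes\Lambda^{\op}$. We use the following standard facts; see \cite{BE} and \cite[VIII.4]{Br}. The quotient of a module of type $\FP_n$ by a submodule of type $\FP_{n-1}$ is of type $\FP_n$. If $M$ is of type $\FP_n$, then $\Tor_i(-,M)$ commutes with direct products for $i<n$. A finitely presented $A$-module $M$ is of type $\FP_2$ if $\Tor_1^A(A^I,M)=0$ for every set $I$.

\begin{prop}\label{hanoi}
Let $\Lambda$ be a finitely presented algebra with a homomorphism $\varepsilon\colon\Lambda\to\F$. There is an $\F[P^4]$-$\Lambda$-bimodule $N$ such that
\begin{enumerate}[(i)]
\item $N$ is of type $\FP_2$ as a bimodule;
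\item $N$ is free over $\Lambda$, with a basis containing a $P^4$-invariant element $e$;
\item there is a $P^4$-invariant linear form $\varepsilon$ on $N$ with $\varepsilon(e)=1$ and $\varepsilon(v\lambda)=\varepsilon(v)\varepsilon(\lambda)$ for $v\in N$ and $\lambda\in\Lambda$;
\item $N$ is finitely presented over $\F[P^4]$.
\end{enumerate}
\end{prop}

The idea is to treat three of the four factors as stacks. Finitely many relations will move a word of any length from one stack to another, as in the Tower of Hanoi. Once a word has been moved away, a relator of $\Lambda$ lying beneath it can be applied.

\begin{proof}
Write $\Lambda=\F\langle\CX\rangle/(\mathcal R)$ with $\CX$ and $\mathcal R$ finite and $0\notin\mathcal R$. Replacing $x$ by $x+1$ if necessary, assume that $\varepsilon(x)=1$ for all $x\in\CX$. We introduce \emph{control letters}, each with a source and a target:
\begin{itemize}
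\item $c_{ij}\colon i\to j$ for distinct $i,j\in\{1,2,3\}$,
\item $c_{01}\colon0\to1$ and $c_{02}\colon0\to2$,
\item $c_r\colon1\to2$ for each $r\in\mathcal R$.
\end{itemize}
Let $\Sigma$ consist of $\CX$, the control letters and a marker $\#$. Take $R$ from Lemma \ref{freelemma}, and write $R=\bigoplus_wR^\circ w$, where $R^\circ$ is the span of a basis over $\F\langle\Sigma\rangle$.

Let $B=R^{\otimes4}$, with factors numbered $0,1,2,3$. It is a matrix ring over $\F[P^4]$, so it is enough to prove (i) and (iv) over $B$. Let $\bar B$ be the corresponding matrix ring over $\F$. For $a\in R$ we write $a^{(i)}$ for $a$ placed in factor $i$. Control letters are always placed in factor $0$. For $k\geq1$, let $B_k$ be the tensor product of the factors other than $k$.

\smallskip
\emph{The construction.} Let $N_1$ be the $B$-$\Lambda$-bimodule with generators $q_0,\dots,q_3$ and relations
\begin{equation}\label{rel1}
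gq_0=q_0\quad(g\in P^4),\qquad x^{(i)}q_i=q_ix\quad(x\in\CX,\ i\geq1).
\end{equation}
Let $N_2$ be its quotient by the relations
\begin{equation}\label{rel2}
c\,\#^{(k)}q_k=q_i\qquad\text{for each control letter }c\colon i\to k.
\end{equation}
For $k=1,2,3$, let $I_k$ be the left ideal of $B_k$ generated by the following elements:
\begin{enumerate}[(a)]
\item $c\,c_{jk}(\#x)^{(j)}-c_{ik}x^{(i)}$, where $\{i,j,k\}=\{1,2,3\}$, $c\colon i\to j$ and $x\in\CX$;
\item if $k=3$, the element $c_{01}c_{13}\#^{(1)}-c_{02}c_{23}\#^{(2)}$;
\item if $k=2$, the elements $c_r\,r^{(1)}$ for $r\in\mathcal R$;
\item if $k\leq2$, the elements $(g-1)c_{0k}$, where $g\in P^4$ has trivial $k$-th coordinate.
\end{enumerate}
Let $N$ be the quotient of $N_2$ by the relations
\begin{equation}\label{rel3}
I_kq_k=0\qquad(k=1,2,3).
\end{equation}

Let $\Lambda$ act on $\bar B$ through $\varepsilon$. Since all letters have augmentation $1$, sending every $q_i$ to $1$ defines a bimodule map $N\to\bar B$. Composing it with a linear form which sends $1$ to $1$ gives (iii), with $e=q_0$.

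\smallskip
\emph{Proof of (i) and (ii).} Put $Y=R\otimes_{\F\langle\CX\rangle}\Lambda$. Then
\[
N_1=(\bar B\otimes\Lambda)\oplus\bigoplus_{k=1}^3B_k\otimes Y .
\]
Let $R'=R^\circ\oplus\bigoplus_cRc$, where $c$ ranges over the control letters. Then $R=(R'\oplus R\#)\otimes\F\langle\CX\rangle$ is free over $\F\langle\CX\rangle$, and so $Y=(R'\oplus R\#)\otimes\Lambda$. The standard bimodule resolution of a free algebra gives an exact sequence
\[
0\longrightarrow(R\otimes\Lambda)^{\CX}\longrightarrow R\otimes\Lambda\longrightarrow Y\longrightarrow0.
\]
As $P$ is finitely presented, $\bar B$ is of type $\FP_2$ over $B$. Therefore $N_1$ is a bimodule of type $\FP_2$.

Grade $B_k$ and $N_1$, as vector spaces, by word length in factor $0$, and put $\bar B\otimes\Lambda$ in degree $0$. The elements $c\,\#^{(k)}q_k$ of (\ref{rel2}) form a basis of a free sub-bimodule $E$ of $N_1$. It has the graded complement
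\[
E'=\Big(\bar B\oplus\bigoplus_k\big((B_k\otimes R')\oplus(B_k'\otimes R\#)\big)\Big)\otimes\Lambda,
\]
where $B_k'$ is a graded complement in $B_k$ of the sum of the $B_kc$ with $c$ of target $k$. The bimodule map $\vartheta\colon E\to N_1$ given by $c\,\#^{(k)}q_k\mapsto q_i$ strictly lowers degrees. Hence $1-\vartheta$ is injective and $N_1=(1-\vartheta)E\oplus E'$. It follows that $N_2=N_1/(1-\vartheta)E$ is of type $\FP_2$, and that $E'\to N_2$ is an isomorphism of right $\Lambda$-modules.

Next, each $I_k$ is a finitely presented $B_k$-module. The generators of types (a) and (b) taken together, each generator of type (c), and the generators of type (d) involve disjoint sets of summands of $\bigoplus_cB_kc$. So we can treat them separately. Those of type (d) generate a copy of the augmentation ideal of $B_k$, which is finitely presented. Each generator of type (c) generates a free module, because the free algebra is a domain. Those of types (a) and (b) freely generate a free module. Indeed, the top degree part of a relation between them is a relation between their components of degree $2$. The monomials in these components differ either in their two control letters or in the letter $x$, so they generate independent free left ideals.

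Using (\ref{rel1}) and (\ref{rel2}), one checks that $\rho\,\#^{(k)}q_k=0$ in $N_2$ for each generator $\rho$ of $I_k$. In the four cases this element equals $q_ix-q_ix$, $\ q_0-q_0$, $\ q_1r$ and $(g-1)q_0$ respectively. The kernel of $N_2\to N$ is the image of $\bigoplus_kI_k\otimes Y$. We have just seen that each $I_k\otimes R\#\otimes\Lambda$ maps to $0$, while $\bigoplus_kI_k\otimes R'\otimes\Lambda$ lies in $E'$ and so maps injectively. The kernel is therefore isomorphic to the finitely presented bimodule
\[
\bigoplus_kI_k\otimes\big(Y/(R\#\otimes\Lambda)\big).
\]
This proves (i). As a right $\Lambda$-module, $N$ is obtained from $E'$ by replacing each $B_k\otimes R'$ by $(B_k/I_k)\otimes R'$. This proves (ii).

\smallskip
\emph{Proof of (iv).} Let $\tilde N$ be the left $B$-module with generators $q_0,\dots,q_3$ and relations (\ref{rel2}) and (\ref{rel3}). It is finitely presented. We claim that in $\tilde N$, for every word $w$ in $\CX$ and every $c\colon i\to j$ with $i\geq1$,
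\begin{equation}\label{move}
c\,(\#w)^{(j)}q_j=w^{(i)}q_i .
\end{equation}
For the empty word this is (\ref{rel2}). Let $w=xv$, and let $k$ be the third index. Elements of different factors commute. Using the induction hypothesis, then (a), then the induction hypothesis again, we get
\[
c\,(\#xv)^{(j)}q_j=(\#v)^{(k)}\,c\,c_{jk}(\#x)^{(j)}q_k=(\#v)^{(k)}c_{ik}x^{(i)}q_k=(xv)^{(i)}q_i .
\]

Put $[i,w]=w^{(i)}q_i$ for $i\geq1$, and $[0,w]=c_{01}(\#w)^{(1)}q_1$, and extend linearly in $w$. By (\ref{move}) and (b),
\[
[0,w]=(\#w)^{(3)}c_{01}c_{13}\#^{(1)}q_3=(\#w)^{(3)}c_{02}c_{23}\#^{(2)}q_3=c_{02}(\#w)^{(2)}q_2 .
\]
By (d), the first expression for $[0,w]$ shows that it is fixed by the factors $0,2,3$ of $P^4$, and the last shows that it is fixed by the factor $1$. For words $u,w$ and $r\in\mathcal R$, equation (\ref{move}) and (c) give
\[
[1,urw]=u^{(1)}(\#w)^{(2)}c_r\,r^{(1)}q_2=0 .
\]
Hence also $[i,urw]=c_{i1}\#^{(1)}[1,urw]=0$ for $i\neq1$. Finally $I_k[k,w]=0$, because $w^{(k)}$ commutes with $B_k$.

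These equations show that the left $B$-linear assignment $q_iw\mapsto[i,w]$ respects the relations of $\Lambda$, and also the relations (\ref{rel1})--(\ref{rel3}) multiplied on the right by any word. So it defines a map $N\to\tilde N$, which is inverse to the natural map $\tilde N\to N$.
\end{proof}

The next lemma gains one degree of finiteness. It is a bimodule analogue of the 1-2-3 theorem for fibre products of groups \cite{BBMS}; see \cite{CS} for the higher versions of that theorem.

\begin{lem}\label{onetwothree}
Let $\Lambda$ be a finitely generated algebra which is of type $\FP_3$ as a bimodule over itself. Let $N$ be a $B$-$\Lambda$-bimodule and $N'$ a $\Lambda$-$B'$-bimodule. Suppose that both are bimodules of type $\FP_2$ and are free over $\Lambda$, that $N$ is finitely presented over $B$, and that $N'$ is finitely presented over $B'$. Then $N\otimes_\Lambda N'$ is a $B$-$B'$-bimodule of type $\FP_2$.
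\end{lem}

\begin{proof}
The bimodule $N\otimes N'$ is finitely presented. Its quotient $N\otimes_\Lambda N'$ is obtained by killing the images of finitely many endomorphisms, so it is finitely presented too. Fix a set $I$ and put $\Pi=(B'\otimes B)^I$. We must show that $\Tor_1^{B\otimes B'^{\op}}(\Pi,N\otimes_\Lambda N')=0$.

Write $\HH_i$ for the Hochschild homology of $\Lambda$-bimodules. Let $D$ be a non-negative complex of bimodules on whose terms $\HH_i$ vanishes for $i>0$; this holds for terms of the form $Y\otimes\Lambda$ or $\Lambda\otimes Y$. The hyperhomology spectral sequence gives an exact sequence
\[
\HH_2(H_0D)\to\HH_0(H_1D)\to H_1(\HH_0D)\to\HH_1(H_0D).
\]
Suppose that $H_0D=(N'\otimes N)^I$. The $\Lambda$-bimodule $N'\otimes N$ is free, and $\HH_1$ and $\HH_2$ commute with products. So the outer terms vanish, and
\begin{equation}\label{five}
\HH_0(H_1D)\cong H_1(\HH_0D).
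\end{equation}

For a vector space $Y$, put
\[
\CT(Y)=\Tor_1^B\big((Y\otimes B)^I,N\big),\qquad\CT'(Y)=\Tor_1^{B'}\big(N',(B'\otimes Y)^I\big).
\]
These are additive functors on vector spaces, and hence exact. Let $C\to N$ and $C'\to N'$ be resolutions by free bimodules.

First take $D=(N'\otimes B)^I\otimes_BC$. As $N$ is finitely presented over $B$, we have $H_0D=(N'\otimes N)^I$. Also $H_1D=\CT(N')$, and
\[
H_1(\HH_0D)=\Tor_1^{B\otimes\Lambda^{\op}}\big((N'\otimes B)^I,N\big)=0,
\]
because $N'\otimes B$ is a free $\Lambda$-$B$-bimodule and $N$ is of type $\FP_2$. By (\ref{five}), $\HH_0(\CT(N'))=0$. Symmetrically, $\HH_0(\CT'(N))=0$.

Now take $D=C'\otimes_{B'}\Pi\otimes_BC$. We have $N'\otimes_{B'}\Pi=(N'\otimes B)^I$, and again $H_0D=(N'\otimes N)^I$. The spectral sequence of this double complex gives an exact sequence of $\Lambda$-bimodules
\[
\CT'(B)\otimes_BN\longrightarrow H_1D\longrightarrow\CT(N')\longrightarrow0 .
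\]
For a left $B$-module $Y$ there is a natural map $\CT'(B)\otimes_BY\to\CT'(Y)$. It is bijective when $Y$ is free of finite rank, and so, by right exactness, when $Y$ is finitely presented. Thus the first term is $\CT'(N)$. Since $\HH_0$ is right exact, $\HH_0(H_1D)=0$, and (\ref{five}) gives $H_1(\HH_0D)=0$. This is the required $\Tor$ group, because $C\otimes_\Lambda C'$ is a free resolution of $N\otimes_\Lambda N'$.
\end{proof}

\begin{cor}\label{embed}
Let $\Lambda$ and $N$ be as in Proposition \ref{hanoi}. Suppose that $\Lambda$ is of type $\FP_3$ as a bimodule and that $P\subseteq\Lambda^\times$. Let $G=P\times P^4\times P^4$ act on $N$ by
\[
(g,g',g'')\cdot v=g'vg^{-1}.
\]
Then $N$ is a finitely presented $\F G$-module, and it embeds in an $\F G$-module $\widehat N$ of type $\FP_2$.
\end{cor}

\begin{proof}
Apply Proposition \ref{hanoi} to $\Lambda^{\op}$ to obtain $N'$ and $e'$. By Lemma \ref{onetwothree}, $U=N\otimes_\Lambda N'$ is of type $\FP_2$ over $\F[P^4\times P^4]$. The map $v\mapsto v\otimes e'$ embeds $N$ in $U$, with the second $P^4$ acting trivially on $N$. Since that factor is finitely generated, $N$ is finitely presented over $\F[P^4\times P^4]$.

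Let $J$ be the kernel of the map $\F P\otimes N\to N$, $\ g\otimes v\mapsto vg^{-1}$, where the first factor of $G$ acts on $\F P$ only. The map $g\otimes v\mapsto g\otimes vg^{-1}$ identifies this finitely presented $\F G$-module with $\F P\otimes N$ under the diagonal action of $P$. It identifies $J$ with $I_P\otimes N$, where $I_P$ is the augmentation ideal. Tensoring a finite presentation of $I_P$ with $N$ exhibits $J$ as the cokernel of a map between finitely presented modules. So $J$ and $N$ are finitely presented. The module $\widehat N=(\F P\otimes U)/J$ is then of type $\FP_2$ and contains $N$.
\end{proof}

\section{Involutions}\label{involutions}

It remains to choose $\Lambda$. We need the following strengthening of Higman's embedding theorem \cite{Hi}. A group is of type $\mathrm F_3$ if it has a classifying space with finite $3$-skeleton.

\begin{fact}[Bartholdi--Mikhailov \cite{BM}; see also \cite{O3}]\label{higman}
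Every countable recursively presented group embeds in a group of type $\mathrm F_3$.
\end{fact}

\begin{lem}\label{algebra}
There are a finitely presented algebra $\Lambda$, of type $\FP_3$ as a bimodule, a homomorphism $\varepsilon\colon\Lambda\to\F$, and a subgroup $P\times\langle\tau\rangle\subseteq\Lambda^\times$ with $\tau$ of order $2$, such that
\begin{enumerate}
\item $\Lambda$ is free as a right module over the group algebra of $\langle\tau\rangle$;
\item for every involution $g\in P$ there is $u\in\Lambda$ with $ug=u\tau$ and $\varepsilon(u)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix an involution $t\in P$. Form the HNN extension of $P$ with one stable letter conjugating each involution to $t$. It is recursively presented, because $P$ has solvable word problem. Embed it in a group $W$ of type $\mathrm F_3$.

Put $A=\F[W\times\langle\tau\rangle]$ and $\sigma=t\tau$. Let $\Lambda$ be obtained from $A$ by adjoining a generator $m$ with the single relation $m\sigma=m$. It is finitely presented. Let $\varepsilon$ send $m$ and all group elements to $1$. If $wgw^{-1}=t$ with $w\in W$, then $u=mw$ satisfies $ug\tau=m\sigma w=u$. This gives (2).

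The algebra $\Lambda$ is the tensor algebra over $A$ of the bimodule $L=A\otimes\big(A/(\sigma-1)A\big)$. As a left $A$-module it is free. As a right $A$-module it is a direct sum of copies of $A$ and of $A/(\sigma-1)A$. Since $\tau$ is central in $W\times\langle\tau\rangle$ and does not lie in $\langle\sigma\rangle$, it fixes no coset of $\langle\sigma\rangle$. This gives (1).

As for any tensor algebra, there is an exact sequence of bimodules
\[
0\longrightarrow\Lambda\otimes_AL\otimes_A\Lambda\longrightarrow\Lambda\otimes_A\Lambda\longrightarrow\Lambda\longrightarrow0 .
\]
The first term is $\Lambda\otimes\big(\Lambda/(\sigma-1)\Lambda\big)$. It has a periodic resolution by free bimodules of rank one, because $\Lambda$ is free as a left $A$-module. The group $W\times\langle\tau\rangle$ is of type $\mathrm F_3$, so $A$ is of type $\FP_3$ as a bimodule. A free bimodule resolution of $A$ stays exact under $\Lambda\otimes_A-\otimes_A\Lambda$, since $\Tor^A_i(\Lambda,\Lambda)=0$ for $i>0$. So the middle term is of type $\FP_3$, and hence so is $\Lambda$.
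\end{proof}

\begin{proof}[Proof of Claim \ref{class}]
Take $\Lambda$ from Lemma \ref{algebra}, and $N\subseteq\widehat N$ from Corollary \ref{embed}. Let $\nu\colon N\to N$ be right multiplication by $1+\tau$. It commutes with $G$. The module $N$ is free over $\Lambda$, hence over the group algebra of $\langle\tau\rangle$, and so $\ker\nu=\nu N$. Therefore $\nu N\cong N/\nu N$ is finitely presented, and $M_1=\widehat N/\nu N$ is of type $\FP_2$. We have an exact complex
\begin{equation}\label{complex}
\cdots\xrightarrow{\ \nu\ }N\xrightarrow{\ \nu\ }N\xrightarrow{\ \nu\ }\widehat N\longrightarrow M_1\longrightarrow0
\end{equation}
with $\widehat N$ in degree $0$. The form $\varepsilon$ on $N$ is $G$-invariant, and $\varepsilon\circ\nu=0$. Place it in degree $2$ and pull it back along a chain map from a free resolution of $M_1$ to (\ref{complex}). This gives a class $\xi_1\in\Ext^2_{\F G}(M_1,\F)$.

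Let $\gamma=(g,g',g'')$ be an involution of $G$ with $g\neq1$. Take $u$ as in Lemma \ref{algebra}, and put $v=eu$. Since $e$ is $P^4$-invariant,
\[
\gamma\cdot v=eug=v\tau .
\]
So $(1+\gamma)v=\nu v$, and $\varepsilon(v)=1$. The trivial module of $\langle\gamma\rangle$ has a resolution by free modules of rank one in which every differential is $1+\gamma$. Sending $1$ to $v$ in each degree defines a chain map from this resolution to (\ref{complex}), which induces a map $j\colon\F\to M_1$. Chain maps over $j$ are unique up to homotopy. So the pullback under $j$ of the restriction of $\xi_1$ is represented by $1\mapsto\varepsilon(v)=1$. This is the non-zero element of $H^2(\langle\gamma\rangle,\F)$. Hence the restriction of $\xi_1$ to $\langle\gamma\rangle$ is non-zero.

Permuting the factors of $G=P^9$, we obtain for each $i\leq9$ a pair $(M_i,\xi_i)$ which does the same for the involutions with non-trivial $i$-th coordinate. Take $M=\bigoplus_iM_i$ and $\xi=(\xi_1,\dots,\xi_9)$.
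\end{proof}

This completes the proof of Theorem \ref{thmsm}. We end with two cases that our methods leave undecided. In Theorem \ref{thmvector}, finite fields are excluded by Zilber's theorem, but their infinite algebraic extensions remain.

\begin{question}
Can condition (2) of Theorem \ref{thmvector} hold for an infinite algebraic extension $K$ of a finite field?
\end{question}

The second case comes from \cite{RS}. The machine of Proposition \ref{machine} follows definable functions and holds boundedly many points, whereas curves are multivalued and their configurations have unbounded size.

\begin{question}
Is every structure generated on $\C$ by finitely many algebraic curves over $\overline\Q$ interpretable in a finitely axiomatizable uncountably categorical theory?
\end{question}

\end{document}
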